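\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bir}{\mathrm{bir}}
\DeclareMathOperator{\Aut}{Aut}
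\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Birational equivalence in families and\\ moduli of unpolarized Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}

Varieties of general type are classified birationally by their canonical models, and these have a moduli space. In smaller Kodaira dimension Viehweg's theory provides moduli spaces of \emph{polarized} manifolds, i.e.\ of pairs $(X,L)$ where $L$ is an ample line bundle. A single birational class occurs many times in these spaces, since it has many models and each model has many polarizations. In this paper we study what happens when one forgets both choices.

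For a smooth projective family $\cX\to S$ let $R\subset S\times S$ be the set of pairs $(s,t)$ such that $X_s$ and $X_t$ are birational. This is a countable union of closed subvarieties \cite{MM}, \cite{KT}, and the problem is to decide when finitely many suffice. Serebrennikov \cite{Ser2} has recently proved that, in a family of good minimal models, each \emph{single} birational class is constructible. Earlier results of this kind are due to Narasimhan and Nori \cite{NN} for abelian varieties, to Szendr\H{o}i \cite{Sze} for Calabi--Yau threefolds and to Serebrennikov \cite{Ser1} for $K$-trivial varieties. These results do not control $R$ itself: for principally polarized abelian surfaces all classes are finite, but $R$ is not constructible. Our first result, contained in Theorem \ref{theo:relation} and Corollary \ref{cor:closed}, says that jumps of the Picard number are the only source of this behaviour.

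\begin{theorem}\label{theo:intro1}
Let $\cX\to S$ be a smooth projective family whose fibres have good minimal models. There is a Zariski closed subset $W\subset S\times S$ with $W\subset R$ which contains all pairs $(s,t)\in R$ such that $X_s$ has the smallest Picard number occurring in the family.

In particular, if $H^2(X_s,\cO_{X_s})=0$, then $R$ is Zariski closed, and any two birational fibres are related by a birational map of uniformly bounded degree.
\end{theorem}

There is no restriction on the dimension or on the Kodaira dimension. Good minimal models are expected to exist for all non-uniruled varieties, and this is classical in dimension at most $3$. A proof of abundance in all dimensions has been announced in \cite{OAI}, but we shall not use it. For uniruled fibres the theorem fails, see Remark \ref{rem:sharp}.

We then turn to moduli. By a \emph{Calabi--Yau manifold} we mean a projective manifold $X$ with torsion canonical bundle and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. In dimension $2$ these are the Enriques surfaces. Theorems \ref{theo:finite} and \ref{theo:unpolarized} give the following.

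\begin{theorem}\label{theo:intro2}
Let $\cD$ be a deformation class of Calabi--Yau manifolds.
\begin{itemize}
\item[\rm(i)] The birational classes in $\cD$ are the points of a normal quasi-projective variety $\cM^{\bir}_{\cD}$, and every smooth projective family with fibres in $\cD$ induces a morphism to $\cM^{\bir}_{\cD}$.
\item[\rm(ii)] The moduli spaces of polarized members of $\cD$, taken for all polarizations of all degrees, are quasi-finite over $\cM^{\bir}_{\cD}$ and fall into finitely many birational classes.
\end{itemize}
\end{theorem}

For Enriques surfaces, part (i) follows from Horikawa's global Torelli theorem \cite{Hor}. Part (ii) is in this case a theorem of Gritsenko and Hulek \cite{GH}, who even obtain finitely many isomorphism classes. They place all moduli spaces between two fixed modular varieties, one of which is a finite cover of the other. Proposition \ref{prop:sandwich} uses the same device for fields of moduli, where no global Torelli theorem is needed.

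In section \ref{sec:single} we give a proof of Serebrennikov's theorem in the form in which we use it. In section \ref{sec:deform} we show that all minimal models of a fibre of minimal Picard number deform together with this fibre. The two facts are combined in section \ref{sec:relation}, and sections \ref{sec:polarized} and \ref{sec:unpolarized} deal with moduli spaces. The ground field is $\CC$.

\section{Minimal models and specialization}\label{sec:prelim}

Varieties are irreducible and reduced, and we write $X\sim Y$ if $X$ and $Y$ are birational. A \emph{smooth family} is a smooth projective morphism $f\colon\cX\to S$ with connected fibres onto a variety. For the minimal model program we follow \cite{KM2}. A \emph{minimal model} is a projective $\QQ$-factorial terminal variety with nef canonical divisor. It is \emph{good} if the canonical divisor is semi-ample. We shall use the following case of \cite[Theorem 1.2]{HMX}.

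\begin{theorem}[Hacon, McKernan, Xu]\label{theo:HMX}
If one fibre of a smooth family $\cX\to S$ has a good minimal model, then all fibres do. If moreover $S$ is smooth, then $\cX$ has a good minimal model over $S$.
\end{theorem}

Since $\CC$ is uncountable, noetherian induction shows:
\begin{equation}\label{equ:compact}
\parbox{0.85\textwidth}{a constructible set which is covered by countably many constructible sets is covered by finitely many of them.}
\end{equation}
Let $k\subset\CC$ be a countable algebraically closed field and let $S$ be a variety defined over $k$. A point $s\in S(\CC)$ has a residue field $k(s)\subset\CC$, and $\sigma\in\Aut(\CC/k)$ fixes $s$ if and only if it fixes $k(s)$ pointwise. We call $s$ \emph{generic} if it lies on no proper closed subset defined over $k$. Equivalently $\trdeg_k k(s)=\dim S$, and then $k(s)\cong k(S)$. The group $\Aut(\CC/k)$ is transitive on the generic points. Every point of $S$ can be joined to a generic point by an irreducible curve, and all but countably many points of such a curve are generic.

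Let $\cX\to S$ and $\cY\to S'$ be flat projective families with integral fibres over schemes of finite type. We fix relatively very ample line bundles and put
$$
R(\cX,\cY)=\{(s,t)\in S\times S' \mid X_s\sim Y_t\}.
$$
Let $R_d(\cX,\cY)$ be the set of pairs for which there is a birational map whose graph in $X_s\times Y_t$ has degree at most $d$. Subvarieties of bounded degree have finitely many Hilbert polynomials. On the relative Hilbert scheme it is a constructible condition to be integral and to map birationally onto both factors. Hence $R_d(\cX,\cY)$ is constructible, and $R(\cX,\cY)$ is the increasing union of these sets.

The next lemma goes back to Matsusaka and Mumford \cite{MM}; for the first step of the proof compare \cite{BBB}.

\begin{lemma}\label{lem:special}
Let $\cX\to B$ be a smooth family and let $\cZ\to B$ be flat and projective with integral fibres. Assume that $X_b\sim Z_b$ for very general $b$. Then $X_b\sim Z_b$ for every $b$ such that $Z_b$ is not ruled.
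\end{lemma}
\begin{proof}
Joining $b$ to a very general point we can assume that $B$ is a smooth curve. One of the countably many families of graphs described above dominates $B$. After a finite base change we thus have a birational map $\cX\dashrightarrow\cZ$ over $B$. The integral Cartier divisor $Z_b$ defines a divisorial valuation with residue field $\CC(Z_b)$, whose centre on $\cX$ lies in $X_b$. If this centre were smaller than $X_b$, then $Z_b$ would be ruled by Abhyankar's theorem \cite[Theorem VI.1.2]{Kol}, as $\cX$ is smooth. So the centre is $X_b$ and $\CC(X_b)=\CC(Z_b)$.
\end{proof}

\section{Fibres birational to a given variety}\label{sec:single}

The theorem in this section is due to Serebrennikov \cite{Ser2}, who works with families of klt good minimal models. We need it for smooth families which may be far from minimal, and we include a proof in order to keep the paper self-contained. Period maps were used for such questions in \cite{Sze} and \cite{Ser1}.

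Let $Y$ be smooth and projective of pure dimension $n$. Its \emph{transcendental lattice} $T(Y)$ is the smallest saturated Hodge substructure of $H^n(Y,\ZZ)/\text{torsion}$ whose complexification contains $H^{n,0}(Y)$. It is primitive for every ample class and is therefore polarized, up to sign, by the cup product. Pull-back under a birational morphism is a split injection of Hodge structures which preserves the cup product and is bijective on $H^{n,0}$. Hence the polarized Hodge structure $T(Y)$ is a birational invariant. So is the number
$$
\|u\|=\int_Y |a|^{2/d}\, i^{n^2}dz\wedge d\bar z
$$
attached to a $d$-canonical form $u$, written locally as $u=a\,(dz)^d$.

We shall use two results. The first is the theorem of Cattani, Deligne and Kaplan \cite[Theorem 1.1]{CDK}. It says that, for a polarized integral variation of Hodge structure of weight $0$ on a smooth variety $U$, the pairs consisting of a point and an integral Hodge class of bounded self-intersection form an algebraic set which is finite over $U$. The second is Kawamata's inequality \cite[Theorem 1.1]{Kaw1}. Let $g\colon V\to C$ be a fibre space of projective manifolds whose geometric generic fibre $F$ has a good minimal model. Then
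\begin{equation}\label{equ:kawamata}
\kappa(V,\omega_{V/C})\ge\kappa(F)+\Var(g).
\end{equation}
Here $\Var(g)=0$ means that $F$ is birational to a variety defined over $\CC$.

\begin{theorem}[Serebrennikov]\label{theo:single}
Let $X$ be a projective manifold with a good minimal model and let $f\colon\cX\to S$ be a smooth family. Then $\Sigma=\{s\in S\mid X_s\sim X\}$ is Zariski closed.
\end{theorem}
\begin{proof}
Passing to a component of the closure of $\Sigma$, we can assume that $\Sigma$ is dense, and we must show that $\Sigma=S$. By Lemma \ref{lem:special}, applied to $\cZ=X\times S$, it is enough to prove this after a dominant base change.

\smallskip
\emph{Step 1: extension of pluricanonical forms.} Choose $m$ such that $A=\bigoplus_jH^0(X,jmK_X)$ is generated by $A_1\ne0$, and let $u_0,\dots,u_N$ be a basis of $A_1$. By the invariance of plurigenera \cite{Siu}, the sheaf $f_*\omega^{jm}_{\cX/S}$ is a vector bundle of rank $\dim A_j$ which commutes with base change. For every $s\in\Sigma$ we choose a birational map $\varphi_s\colon X_s\dashrightarrow X$. The forms $\varphi_s^*u_i$ define a point of the frame bundle of $f_*\omega^m_{\cX/S}$. The closure of the set of these points has a component dominating $S$. We replace $S$ by the smooth locus of this component, and $\Sigma$ by the dense set of chosen points on it.

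We now have sections $v_i$ of $\omega^m_{\cX/S}$ with $v_i(s)=\varphi_s^*u_i$ for $s\in\Sigma$. By density the $v_i$ satisfy all homogeneous relations between the $u_i$. Hence every $u\in A_j$ determines a section $\tilde u$ of $\omega^{jm}_{\cX/S}$, depending linearly on $u$, such that $\tilde u(s)=\varphi_s^*u$ for $s\in\Sigma$.

\smallskip
\emph{Step 2: we have $\|\tilde u(s)\|=\|u\|$ for all $s\in S$.} Let $u\ne0$ and $d=jm$. Let $Y$ be a resolution, possibly disconnected, of the cover $\{x^d=u\}$ in the total space of $\omega_X$. It carries a tautological $n$-form $\theta$ with $\|\theta\|=d\,\|u\|$. The same construction for $\tilde u$ gives, over a dense open set $U\subset S$, a smooth projective morphism $\cY\to U$ with a relative $n$-form $\tilde\theta$. Let $\mathbb V$ be the variation of Hodge structure formed by the primitive classes in $H^n(Y_s,\ZZ)/\text{torsion}$.

For $s\in\Sigma\cap U$ the map $\varphi_s$ lifts to a birational map $Y_s\dashrightarrow Y$. This gives an isometric embedding of Hodge structures
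$$
\iota_s\colon T(Y)\to\mathbb V_s,\qquad \iota_s(\theta)=\tilde\theta(s).
$$
The variation $\Hom(T(Y),\mathbb V)$ has weight $0$ and is polarized by $\tr(\alpha^\dagger\beta)$, where $\dagger$ denotes the adjoint. The $\iota_s$ are integral Hodge classes, all of self-intersection $\operatorname{rank}T(Y)$. By \cite{CDK} the pairs $(s,\iota_s)$ lie in an algebraic set finite over $U$. Let $B$ be the smooth locus of a component of their Zariski closure which dominates $U$.

On $B$ we have a tautological flat section $\iota$. It is isometric at the points $(s,\iota_s)$ and hence everywhere. The flat section $\iota(\theta)$ is algebraic, because the Gauss--Manin connection is regular \cite{Del}. It agrees with the algebraic section $\tilde\theta$ on a Zariski dense set, and so $\iota(\theta)=\tilde\theta$ on $B$. The norm of an $n$-form is computed by the cup product, which gives $\|\tilde\theta\|=\|\theta\|$ on $B$. This proves the claim on a dense Zariski open subset of $S$, and by continuity on all of $S$.

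\smallskip
\emph{Step 3: restriction to curves.} Join a given point $s\in S$ to a point of $\Sigma$ by an irreducible curve. After a finite base change the family over this curve has a semistable model $g\colon V\to C$ with $V$ and $C$ smooth and projective. It agrees with the pull-back of $\cX$ over an open set $C^0$.

Let $w_1,\dots,w_r$ be a basis of $A_j$ and $d=jm$. By Step 2 the forms $\tilde w_i(t)$ are linearly independent, hence a basis of $H^0(V_t,dK_{V_t})$, for all $t\in C^0$. A section $\tau\in H^0(V,\omega^d_{V/C})$ can thus be written as $\sum a_i\tilde w_i$ with holomorphic functions $a_i$ on $C^0$. Using Step 2 again we find a constant $c>0$ with
$$
\|\tau(t)\|=\Bigl\|\sum a_i(t)w_i\Bigr\|\ge c\,\max_i|a_i(t)|^{2/d}.
$$
Let $t$ be a local coordinate at a point of $C\setminus C^0$. Locally on $V$ we have $t=z_0\cdots z_p$, and $\omega_{V/C}$ is generated by $\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_p}{z_p}\wedge dz_{p+1}\wedge\dots\wedge dz_n$. Hence $\|\tau(t)\|=O(|\log|t||^n)$ for $t\to0$. It follows that the $a_i$ extend holomorphically to $C$ and are constant. Therefore $h^0(V,\omega_{V/C}^{jm})\le\dim A_j$ for all $j$, and $\kappa(V,\omega_{V/C})\le\kappa(X)$.

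By Theorem \ref{theo:HMX} and (\ref{equ:kawamata}) we obtain $\Var(g)=0$. So the general fibres over our curve are birational to a fixed variety, which is not ruled. By Lemma \ref{lem:special} this holds for all fibres of $\cX$ over the curve. In particular $X_s\sim X$.
\end{proof}

\begin{corollary}\label{cor:single}
Let $X$ be as above and let $\cZ\to H$ be a flat projective family with integral fibres over a scheme of finite type. Then $\{h\in H\mid Z_h\sim X\}$ is constructible.
\end{corollary}
\begin{proof}
By resolution of singularities and generic smoothness, $H$ has a finite stratification such that over each stratum $\cZ$ is fibrewise birational to a smooth family.
\end{proof}

\section{Deformations of birational models}\label{sec:deform}

In this section $(C,0)$ is a smooth pointed curve, which we shall freely replace by an \'etale neighbourhood of $0$. A \emph{deformation} of a normal projective variety $V_0$ is a flat projective morphism $\cV\to C$ with central fibre $V_0$. We can assume that $\cV$ and all fibres are normal varieties.

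We want to carry a deformation along the steps of the minimal model program of its central fibre. For threefolds this technique is due to Koll\'ar and Mori \cite[\S\S 11, 12]{KM1}. Discrepancy arguments like the one in Lemma \ref{lem:flip} can be found in \cite{dFH} and \cite{HMX}.

\begin{definition}
A deformation $\cV\to C$ is \emph{admissible} if every line bundle on $V_0$ extends to $\cV$ over some \'etale neighbourhood of $0$.
\end{definition}

By Grothendieck's existence theorem and Artin approximation \cite{Art}, a line bundle extends in this sense as soon as it extends compatibly to all infinitesimal neighbourhoods $V_{(j)}$ of $V_0$.

\begin{lemma}\label{lem:admissible}
{\rm(i)} If a positive power of $L\in\Pic(V_0)$ extends, then so does $L$.

{\rm(ii)} A smooth family $\cX\to C$ with $\rho(X_0)\le\rho(X_t)$ for all $t$ is admissible.
\end{lemma}
\begin{proof}
(i) Let $\cN$ extend $L^e$, and assume that $L_j\in\Pic(V_{(j)})$ extends $L$ with $L_j^e\cong\cN|_{V_{(j)}}$. In the exact sequence
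$$
H^1(V_0,\cO_{V_0})\to\Pic(V_{(j+1)})\to\Pic(V_{(j)})\to H^2(V_0,\cO_{V_0})
$$
the outer terms are complex vector spaces. The obstruction to lifting $L_j$ is killed by $e$ and so vanishes. Since the first group is divisible, we can correct the lift so that its $e$-th power is $\cN|_{V_{(j+1)}}$.

(ii) Let $\Delta\subset C$ be a small disc around $0$. The classes in $H^2(X_0,\QQ)$ which stay of type $(1,1)$ over $\Delta$ form a subspace of $\NS(X_0)_\QQ$. Its dimension is the Picard number of a very general fibre, so by assumption it is all of $\NS(X_0)_\QQ$. The sheaves $R^if_*\cO_\cX$ are locally free and commute with base change. Hence, for $L\in\Pic(X_0)$, the class $c_1(L)\in H^2(\cX_\Delta,\ZZ)$ maps to zero in $H^2(\cX_\Delta,\cO)$, and $H^1(\cX_\Delta,\cO)\to H^1(X_0,\cO)$ is onto. The exponential sequence now shows that $L$ extends to $\cX_\Delta$, and in particular to all infinitesimal neighbourhoods.
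\end{proof}

\begin{lemma}\label{lem:contraction}
Let $\cV$ be an admissible deformation of $V_0$. Let $g\colon V_0\to Z_0$ be a birational morphism onto a normal projective variety with $R^1g_*\cO_{V_0}=0$. Then $g$ extends to a birational morphism $G\colon\cV\to\cZ$ onto an admissible deformation of $Z_0$.
\end{lemma}
\begin{proof}
Let $A$ be very ample on $Z_0$ with $H^1(Z_0,A^j)=0$ for $j\ge1$, and let $\cA$ extend $g^*A$. Since $H^1(V_0,g^*A^j)=0$, all sections of $g^*A^j$ lift. Thus $\cA$ is relatively generated near $0$. It defines a morphism $G$ onto $\cZ=\Proj\bigoplus_j\pi_*\cA^j$, where $\pi$ is the map to $C$. The central fibre of $\cZ$ is $Z_0$ and $G$ extends $g$. As $G_*\cO_\cV=\cO_\cZ$ and the dimensions agree, $G$ is birational.

Let $B\in\Pic(Z_0)$ and let $\cB$ extend $g^*B$. From $R^1g_*g^*B=0$ and Nakayama's lemma we get $R^1G_*\cB=0$ along $Z_0$. Hence $G_*\cB\to B$ is surjective. A lift of a local generator of $B$ at $z\in Z_0$ has no zero on $G^{-1}(z)$, so it trivializes $\cB$ over a neighbourhood of $z$. Therefore $G_*\cB$ is a line bundle near $Z_0$ which extends $B$.
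\end{proof}

\begin{lemma}\label{lem:flip}
Let $\cV$ be an admissible deformation of a $\QQ$-factorial terminal variety $V_0$. Let $g\colon V_0\to Z_0$ be a small extremal contraction such that $-K_{V_0}$ is $g$-nef, and let $V_0^+\to Z_0$ be its flip or flop. Then $V_0^+$ has an admissible deformation which is birational to $\cV$ over $C$.
\end{lemma}
\begin{proof}
By Kawamata--Viehweg vanishing $R^1g_*\cO_{V_0}=0$, so Lemma \ref{lem:contraction} gives an extension $G\colon\cV\to\cZ$. The exceptional locus of $G$ meets $V_0$ in that of $g$. Hence $G$ is small after shrinking $C$.

Extend a $g$-antiample line bundle to $\cV$ and twist it by a sufficiently ample line bundle from $\cZ$. Since $G$ is an isomorphism at the generic point of $V_0$, the result has a section whose divisor $\cE$ does not contain $V_0$. Put $\Theta=\varepsilon\cE$ and $\Theta_0=\Theta|_{V_0}$, where $\varepsilon>0$ is rational and so small that $(V_0,\Theta_0)$ is terminal and klt. The total space of a deformation of canonical singularities over a smooth curve is canonical \cite{Kaw2}, so $K_\cV$ is $\QQ$-Cartier. By inversion of adjunction \cite[Theorem 5.50]{KM2} the pair $(\cV,V_0+\Theta)$ is plt near $V_0$. Moreover $-(K_\cV+\Theta)$ is $G$-ample near $V_0$.

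Let $\cV^+\to\cZ$ be the log canonical model of the klt pair $(\cV,\Theta)$ over $\cZ$, which exists by \cite[Theorem 1.2]{BCHM}. This morphism is small, so the central fibre $V_0'$ of $\cV^+$ is the strict transform of $V_0$. On a common resolution, with maps $p$ to $\cV$ and $q$ to $\cV^+$, we have by \cite[Lemma 3.38]{KM2}
\begin{equation}\label{equ:negativity}
p^*(K_\cV+V_0+\Theta)=q^*(K_{\cV^+}+V_0'+\Theta^+)+F,
\end{equation}
where $F$ is effective and exceptional. Hence $(\cV^+,V_0'+\Theta^+)$ is plt and $V_0'$ is normal \cite[Proposition 5.51]{KM2}. By adjunction $K_{\cV^+}+V_0'+\Theta^+$ restricts to $K_{V_0'}+\Theta'$ with $\Theta'\ge0$, and this divisor is ample over $Z_0$.

We claim that $V_0'\to Z_0$ is small. Suppose that it contracts a prime divisor $E$. Then $E$ is exceptional over $V_0$, because $g$ is small. Restricting (\ref{equ:negativity}) to the strict transform of $V_0$ we obtain for the discrepancies
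$$
0<a(E,V_0,\Theta_0)\le a(E,V_0',\Theta')\le0,
$$
which is absurd. Over the open set where $g$ is an isomorphism nothing has been changed, so $\Theta'$ is the strict transform of $\Theta_0$. Hence $V_0'$ is the $(K_{V_0}+\Theta_0)$-flip of $g$, that is, $V_0'=V_0^+$.

Finally, by the contraction theorem every divisor on $V_0$ is $\QQ$-linearly equivalent to a rational multiple of $K_{V_0}+\Theta_0$ plus the pull-back of a $\QQ$-Cartier divisor on $Z_0$. Taking strict transforms we get the same statement on $V_0^+$ for $K_{V_0^+}+\Theta'$. Suitable multiples of both summands extend to $\cV^+$. By Lemma \ref{lem:admissible} (i) the deformation $\cV^+$ is admissible.
\end{proof}

\begin{proposition}\label{prop:deform}
Let $\cX\to C$ be a smooth family such that $X_0$ has a good minimal model and $\rho(X_0)\le\rho(X_t)$ for all $t$. Let $Z_0\sim X_0$ be a projective variety with canonical singularities and nef canonical divisor. Then $Z_0$ has an admissible deformation $\cZ$ with $Z_t\sim X_t$ for general $t$.
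\end{proposition}
\begin{proof}
Since $X_0$ has a good minimal model, a minimal model program with scaling leads from $X_0$ to a minimal model $X'$ in finitely many divisorial contractions and flips \cite[Proposition 2.5]{Lai}. By \cite[Corollary 1.4.3]{BCHM} there is a crepant birational morphism $Z'\to Z_0$ from a minimal model. By \cite{Kaw3} the minimal models $X'$ and $Z'$ are connected by flops.

The deformation $\cX$ is admissible by Lemma \ref{lem:admissible} (ii). We follow the chain from $X_0$ to $Z_0$, using Lemma \ref{lem:flip} for the flips and flops and Lemma \ref{lem:contraction} for the other steps. The latter applies because all varieties in the chain have rational singularities.
\end{proof}

\section{The birational equivalence relation}\label{sec:relation}

The \emph{Noether--Lefschetz locus} $\NL\subset S$ of a smooth family $\cX\to S$ is the set of points where the Picard number is not minimal. It is a countable union of proper closed subvarieties. If $H^2(X_s,\cO_{X_s})=0$, then $\rho(X_s)=b_2(X_s)$ for all $s$ and $\NL$ is empty.

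\begin{theorem}\label{theo:relation}
Let $\cX\to S$ and $\cY\to S'$ be smooth families whose fibres have good minimal models, and let $R=R(\cX,\cY)$. There is a Zariski closed set $W\subset S\times S'$ with
$$
R\setminus(\NL\times S')\subset W\subset R.
$$
\end{theorem}
\begin{proof}
A deformation of $Y_t$ need not stay inside the family $\cY$, so we first enlarge this family. By Theorem \ref{theo:HMX} and noetherian induction, $S'$ has a finite stratification with the following property. Over each stratum there is a flat family of subvarieties of a projective space whose fibre over $t$ is birational to $Y_t$, has canonical singularities and nef canonical divisor, and satisfies $H^1(\cO(1))=0$. In each of the finitely many Hilbert schemes which occur we take the open set of \emph{all} integral subschemes. Let $H$ be the disjoint union of these open sets and $\cZ\to H$ the universal family. We obtain a map $c\colon S'\to H$, which is a morphism on each stratum, such that $Z_{c(t)}\sim Y_t$.

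Put $Q=R(\cX,\cZ)$ and $Q_d=R_d(\cX,\cZ)$. Choose a countable algebraically closed field $k$ over which $S$, $H$ and all $Q_d$ are defined. The fibre of $Q$ over a generic point of $S$ is constructible by Corollary \ref{cor:single}. By (\ref{equ:compact}) it equals the fibre of $Q_d$ for some $d$. As $\Aut(\CC/k)$ preserves $Q$ and $Q_d$, the same $d$ works for all generic points:
\begin{equation}\label{equ:generic}
(s,h)\in Q\ \text{ and $s$ generic}\quad\Longrightarrow\quad(s,h)\in Q_d.
\end{equation}
Let $\overline{Q_d}$ be the closure in $S\times H$ and consider the constructible set
$$
W'=\{(s,t)\in S\times S'\mid (s,c(t))\in\overline{Q_d}\}.
$$
The varieties $Z_{c(t)}$ are not ruled. Hence Lemma \ref{lem:special}, applied to the components of $\overline{Q_d}$, shows that $W'\subset R$. By the same lemma the closure $W$ of $W'$ is contained in $R$.

It remains to show that every $(s,t)\in R$ with $s\notin\NL$ lies in $W'$. Choose a smooth curve $C\to S$ which maps $0$ to $s$ and whose image contains a generic point. We apply Proposition \ref{prop:deform} to the pull-back of $\cX$ and to the model $Z_{c(t)}$ of $X_s$. The resulting deformation is admissible, so $\cO(1)$ extends. Since $H^1(Z_{c(t)},\cO(1))=0$, the homogeneous coordinates extend as well, and near $0$ they embed the deformation into the same projective space. This gives a morphism
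$$
\gamma\colon C\to S\times H,\qquad\gamma(0)=(s,c(t)).
$$
All but countably many points of $C$ are mapped to points of $Q$ whose first coordinate is generic. By (\ref{equ:generic}) they are mapped to $Q_d$. Hence $\gamma(0)\in\overline{Q_d}$.
\end{proof}

\begin{corollary}\label{cor:closed}
There is a number $d$ such that, whenever $s\notin\NL$ and $X_s\sim Y_t$, some birational map $X_s\dashrightarrow Y_t$ has a graph of degree at most $d$. If the Picard number of $X_s$ is constant, in particular if $H^2(X_s,\cO_{X_s})=0$, then $R(\cX,\cY)$ is Zariski closed.
\end{corollary}
\begin{proof}
By (\ref{equ:compact}) we have $W\subset R_d(\cX,\cY)$ for some $d$. If $\NL$ is empty, then $R=W$.
\end{proof}

For $\cY=\cX$ this proves Theorem \ref{theo:intro1}.

\begin{remark}\label{rem:sharp}
(i) The Noether--Lefschetz locus has to be excluded. Let $\cX=\cY$ be the universal principally polarized abelian surface with level-$3$ structure. The fibres of $R\to S$ are finite by \cite{NN}. If $R$ were constructible, their cardinality would be bounded. But the number of isomorphism classes of principal polarizations on a product of two isogenous elliptic curves is a class number, and is unbounded \cite{Lan}.

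(ii) Uniruled fibres have to be excluded. The smooth hypersurfaces of bidegree $(2,2)$ in $\PP^2\times\PP^3$ satisfy $H^2(\cO)=0$. By \cite{HPT} the rational ones are dense and the very general one is not rational.
\end{remark}

\section{Moduli spaces of polarized manifolds}\label{sec:polarized}

In this section all manifolds $X$ are projective with semi-ample canonical bundle and satisfy $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. In particular $\Pic(X)$ is finitely generated.

By \cite[Theorem 1.13]{Vie} the pairs $(X,L)$ with $L$ ample and with given polynomial $P(a,b)=\chi(L^a\otimes\omega_X^b)$ have a quasi-projective coarse moduli space $\cM_P$. Its normalization is the quotient by a finite group of a normal scheme $\widehat\cM_P$, which carries a polarized family inducing the map to $\cM_P$ \cite[Theorem 9.25]{Vie}. By a \emph{component} we mean an irreducible component of some $\cM_P$ with its reduced structure.

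We fix a countable algebraically closed field $k\subset\CC$. The spaces $\cM_P$ are constructed from Hilbert schemes. They and their components are defined over $k$, and $\sigma\in\Aut(\CC/k)$ maps the point $[X,L]$ to the point $[X^\sigma,L^\sigma]$ of the conjugate pair. We write $k(X,L)$ for the residue field of $[X,L]$. This is the field of moduli in the sense of Matsusaka and Shimura.

\begin{lemma}\label{lem:finitefibre}
For given $P$ the set $F_P(X)=\{[X',L']\in\cM_P\mid X'\sim X\}$ is finite, and its cardinality is bounded independently of $X$.
\end{lemma}
\begin{proof}
The set is closed by Theorem \ref{theo:single}, applied to $\widehat\cM_P$. A birational map $X'\dashrightarrow X$ is an isomorphism in codimension $1$, as both canonical bundles are nef. If $L\in\Pic(X)$ is the strict transform of $L'$, then $(X',L')$ can be recovered from the section ring of $L$. Since $\Pic(X)$ is countable, $F_P(X)$ is countable and hence finite. By Corollary \ref{cor:closed} birational equivalence is a closed relation on $\widehat\cM_P$. It is quasi-finite over $\widehat\cM_P$, so its fibres have bounded cardinality.
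\end{proof}

We now introduce a field of moduli which depends only on the birational class of $X$. Let $k^{\bir}(X)\subset\CC$ be the fixed field of the group
$$
G_X=\{\sigma\in\Aut(\CC/k)\mid X^\sigma\sim X\}.
$$

\begin{proposition}\label{prop:sandwich}
We have $G_X=\Aut(\CC/k^{\bir}(X))$. There is a finite extension $\widetilde k(X)$ of $k^{\bir}(X)$ such that for all ample line bundles $L$ on $X$
\begin{equation}\label{equ:sandwich}
k^{\bir}(X)\subset k(X,L)\subset\widetilde k(X).
\end{equation}
\end{proposition}
\begin{proof}
Let $L$ be ample with polynomial $P$. The finite non-empty set $F_P(X)$ is a point of a symmetric power of $\cM_P$. Let $K_0$ be its residue field. Since $\sigma F_P(X)=F_P(X^\sigma)$, the stabilizer $\Aut(\CC/K_0)$ of this point is $G_X$. The fixed field of $\Aut(\CC/K_0)$ is $K_0$, so $K_0=k^{\bir}(X)$. An automorphism which fixes $[X,L]$ lies in $G_X$, and this gives the first inclusion. The orbit of $[X,L]$ under $G_X$ is finite, so $k(X,L)$ is algebraic over $k^{\bir}(X)$.

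Let $K$ be a finitely generated extension of $k$ over which $X$ and a set of generators of $\Pic(X)$ are defined. Then $k(X,L)\subset K$ for all $L$. We take for $\widetilde k(X)$ the algebraic closure of $k^{\bir}(X)$ in $K$. This is a finite extension, because $K$ is finitely generated.
\end{proof}

In particular $\trdeg_kk(X,L)$ depends only on the birational class of $X$. We call two components $M$ and $M'$ \emph{related} if they have generic points $[X,L]$ and $[X,L']$ with the same manifold $X$. Applying $\Aut(\CC/k)$ we see that one can then prescribe the generic point $[X,L]$ of $M$. Hence this is an equivalence relation.

\begin{lemma}\label{lem:related}
Let $L$ and $L'$ be ample line bundles on $X$. Every component $M$ through $[X,L]$ is related to a component $M'$ through $[X,L']$.
\end{lemma}
\begin{proof}
Using $\widehat\cM_P$ we find a smooth polarized family $(X_t,L_t)$ over a curve with central fibre $(X,L)$, such that $[X_t,L_t]$ is generic in $M$ for very general $t$. By Lemma \ref{lem:admissible} (ii) the bundle $L'$ extends, and it stays ample near $0$. The points $[X_t,L'_t]$ lie on a component $M'$ through $[X,L']$. For very general $t$ we have
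\begin{equation}\label{equ:dim}
\dim M=\trdeg_kk(X_t,L_t)=\trdeg_kk(X_t,L_t')\le\dim M'.
\end{equation}
We fix such a $t$ and repeat the argument, starting from the point $[X_t,L'_t]$ of $M'$ and the bundle $L_t$. It yields a component through $[X_t,L_t]$ of dimension at least $\dim M'$. But a generic point of $M$ lies on no other component. Hence equality holds in (\ref{equ:dim}), and $[X_t,L_t']$ is generic in $M'$.
\end{proof}

Two manifolds are in the same \emph{deformation class} if they are connected by a chain of smooth families. Deformations of a Calabi--Yau manifold are unobstructed \cite{Ran}, and line bundles extend uniquely to them. At such a point $\cM_P$ is therefore locally the quotient of the smooth Kuranishi space by a finite group. In particular it is normal there, and exactly one component passes through the point. The components obtained from the members of a class $\cD$ will be called the \emph{polarized moduli spaces of $\cD$}.

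\begin{theorem}\label{theo:finite}
{\rm(i)} Let $X$ be a projective manifold with semi-ample canonical bundle and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. The components through the points $[X,L]$, where $L$ runs through all ample line bundles, fall into finitely many birational classes.

{\rm(ii)} The polarized moduli spaces of a deformation class of Calabi--Yau manifolds are all related, and they fall into finitely many birational classes.
\end{theorem}
\begin{proof}
Let $[Y,L]$ be a generic point of a component $M$. The function field over $k$ of a component related to $M$ is isomorphic to $k(Y,L')$ for some $L'$. By (\ref{equ:sandwich}) this is an intermediate field of one fixed finite extension in characteristic $0$, and there are only finitely many such fields. So the components related to $M$ fall into finitely many birational classes.

For (i) fix one ample line bundle $L_0$. By Lemma \ref{lem:related} every component in question is related to one of the finitely many components through $[X,L_0]$. For (ii) note that the fibres of a polarized smooth family all lie in one polarized moduli space. By Lemma \ref{lem:related} a change of polarization replaces this space by a related one.
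\end{proof}

\section{Moduli spaces of unpolarized Calabi--Yau manifolds}\label{sec:unpolarized}

Let $\cD$ be a deformation class of Calabi--Yau manifolds of dimension $n$. We want to find a model of the field $k^{\bir}(X)$ on which every birational class in $\cD$ is represented by exactly one point. For this we use a period map which does not involve a polarization.

Let $X\in\cD$ and let $\widetilde X\to X$ be the cyclic \'etale cover defined by $\omega_X$. These covers form a family over the Kuranishi space of $X$. Let $\Lambda_X\subset H^n(\widetilde X,\ZZ)/\text{torsion}$ be the smallest saturated sublattice which underlies a subvariation of Hodge structure containing $H^{n,0}$. It contains $T(\widetilde X)$, and it equals the transcendental lattice at very general points of the Kuranishi space. Hence it is polarized, up to sign, by the cup product. By openness of versality its isometry class $\Lambda$ and its Hodge numbers are constant on $\cD$. If $\Omega$ is the corresponding period domain and $\Gamma$ the isometry group of $\Lambda$, we obtain a period point
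$$
\wp(X)\in\Gamma\backslash\Omega.
$$
Contraction with the volume form embeds $H^1(X,T_X)$ into $H^{n-1,1}(\widetilde X)$. Therefore the local period map is an immersion of the Kuranishi space.

Bakker, Brunebarbe and Tsimerman \cite[Theorem 1.1]{BBT} have shown that a period map on a reduced separated scheme of finite type factors, in a unique way, as a dominant morphism to a reduced quasi-projective scheme followed by a closed analytic immersion into $\Gamma\backslash\Omega$. Let $M$ be a polarized moduli space of $\cD$. We apply this theorem to the part of $\widehat\cM_P$ lying over $M$ and divide by the finite group. This gives a dominant quasi-finite morphism $\wp_M\colon M\to\cP$ to a quasi-projective variety $\cP$ which is closed in $\Gamma\backslash\Omega$.

The variety $\cP$ does not depend on $M$. Indeed, suppose that $M$ and $M'$ contain the same manifold. The two irreducible analytic sets $\cP$ and $\cP'$ contain the image of its Kuranishi space, and all three have the same dimension. So the sets coincide. The algebraic structures agree by the uniqueness statement, applied to the disjoint union of the two covers. Any two polarized moduli spaces of $\cD$ are linked by a chain of such pairs.

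\begin{theorem}\label{theo:unpolarized}
There are a normal quasi-projective variety $\cM^{\bir}_\cD$ and a bijection
$$
\cM^{\bir}_\cD\stackrel{1:1}{\longleftrightarrow}\cD/\!\sim
$$
such that every smooth family $\cX\to S$ with fibres in $\cD$ induces a morphism $S\to\cM^{\bir}_\cD$. For every polarized moduli space $M$ of $\cD$ the forgetful map $M\to\cM^{\bir}_\cD$ is an open quasi-finite morphism.
\end{theorem}
\begin{proof}
There are countably many spaces $M$, so we can choose $k$ such that $\cP$ and all $\wp_M$ are defined over $k$. By Baire's theorem one of these spaces has a generic point $[X,L]$ with $T(\widetilde X)=\Lambda_X$. By Theorem \ref{theo:finite} (ii) every $M$ has a generic point $x_M=[X,L_M]$ with this same manifold $X$. The point $y=\wp(X)$ is generic in $\cP$.

If $X'\in\cD$ is birational to $X$, then $T(\widetilde{X'})\cong T(\widetilde X)$. Comparing ranks we get $T(\widetilde{X'})=\Lambda_{X'}$ and thus $\wp(X')=y$. Applied to $X'=X^\sigma$ this shows that $G_X$ fixes $y$. Hence we have finite extensions
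$$
k(y)\subset k^{\bir}(X)\subset k(x_M).
$$
Let $N$ be the normalization of $\cP$ in $k^{\bir}(X)$. It is a normal quasi-projective variety, with a generic point $\nu$ given by the inclusion $k^{\bir}(X)\subset\CC$. The second extension defines a dominant rational map $\beta_M\colon M\dashrightarrow N$ over $\cP$ with $\beta_M(x_M)=\nu$. Since $M$ is normal and $N\to\cP$ is finite, $\beta_M$ is a morphism. It is quasi-finite and dominant, and $N$ is normal, so it is universally open.

We claim that for all $x=[Y,A]\in M$ and $x'=[Y',A']\in M'$
\begin{equation}\label{equ:claim}
\beta_M(x)=\beta_{M'}(x')\quad\Longleftrightarrow\quad Y\sim Y'.
\end{equation}
Assume first that both points are generic, say $x=\sigma x_M$ and $x'=\tau x_{M'}$. The left hand side says that $\sigma\nu=\tau\nu$, i.e.\ that $\tau^{-1}\sigma$ fixes $k^{\bir}(X)$. By Proposition \ref{prop:sandwich} this is equivalent to $X^\sigma\sim X^\tau$, as required.

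Now let $x$ and $x'$ be arbitrary points with the same image, and let $B$ be an irreducible component of $M\times_NM'$ through $(x,x')$. Both projections of the fibre product are open, so $B$ dominates $M$ and $M'$. A very general point of $B$ is thus a pair of generic points, and these are birational. Choose a subvariety of $\widehat\cM_P\times\widehat\cM_{P'}$ which maps onto $B$. Lemma \ref{lem:special}, applied to the two families over it, gives $Y\sim Y'$.

Conversely let $Y\sim Y'$. Choose a smooth polarized family over a curve $C$ with central fibre $(Y,A)$ whose moduli point $x_t$ is generic in $M$ for very general $t$. The Picard number is constant in this family. By Proposition \ref{prop:deform} we obtain a deformation of $(Y',A')$, smooth near $0$, whose general fibres are birational to those of the first family. Let $x'_t\in M'$ be its moduli points. For very general $t$ the fields $k(x_t)$ and $k(x_t')$ have the same transcendence degree. As $\dim M=\dim M'$, the point $x_t'$ is generic too. Hence $\beta_M(x_t)=\beta_{M'}(x'_t)$ for very general $t$, and by continuity for $t=0$. This proves (\ref{equ:claim}).

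We define $\cM^{\bir}_\cD$ as the union of the open sets $\beta_M(M)\subset N$. By (\ref{equ:claim}) its points correspond bijectively to the birational classes in $\cD$. Given a smooth family over $S$, a relatively ample line bundle defines a morphism from $S$ to some $M$. Its composition with $\beta_M$ sends $s$ to the class of $X_s$.
\end{proof}

Together with Theorem \ref{theo:finite} this proves Theorem \ref{theo:intro2}. Since $\cM^{\bir}_\cD$ is noetherian, finitely many of the open sets $\beta_M(M)$ cover it, and we obtain

\begin{corollary}
There are finitely many polarized moduli spaces of $\cD$ such that every member of $\cD$ is birational to a manifold parametrized by one of them.
\end{corollary}

Our argument determines the polarized moduli spaces only birationally. Each of them is an open subset of the normalization of $\cM^{\bir}_\cD$ in one of finitely many fields, but which open subset occurs depends on the locus where the polarization ceases to be ample. For Enriques surfaces the next question has a positive answer by \cite{GH}.

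\begin{question}
Do the polarized moduli spaces of a deformation class of Calabi--Yau manifolds fall into finitely many isomorphism classes?
\end{question}

\end{document}
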